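\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}\newtheorem{rem}[teo]{Remark}

\title{On the bumpy metric theorem for Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bumpy metrics are generic among the solutions of the Einstein equation. Let $M$ be a compact manifold with boundary, of dimension at least four, with $\pi_1(M,\partial M)=0$. For a $C^\infty$-generic Riemannian metric satisfying $\Ric_g=\Lambda g$, no closed immersed minimal submanifold of the interior has a nontrivial Jacobi field. All dimensions and all finite coverings are allowed, so closed geodesics and their iterates are included. An analogous result is obtained for Poincar\'e--Einstein metrics.
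\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric is called \emph{bumpy} if all its closed immersed minimal submanifolds are nondegenerate, that is, have no nonzero normal Jacobi field. This is the usual hypothesis in the Morse theory of length and area, and it holds for generic metrics. For closed geodesics, this is the theorem of Abraham \cite{Abr} and Anosov \cite{Ano}, refined by Klingenberg and Takens \cite{KT}. White proved it for submanifolds of any dimension \cite{Whi1}, and later included multiple coverings and the $C^\infty$-topology \cite{Whi2}. The theorem remains true in a fixed conformal class \cite{Whi3}, and it has a version for geodesic nets \cite{Sta}. All these proofs modify the metric in a small ball. Real analytic versions, such as \cite{Cla}, use the fact that a local modification can be approximated by analytic ones, following \cite{BT}.

It is natural to ask whether the theorem holds within the class of \emph{Einstein} metrics. On a closed manifold it does not, since the round sphere has no nontrivial Einstein deformations. On a compact manifold $M$ with boundary and with $\pi_1(M,\partial M)=0$, however, Anderson \cite{And} showed that the Einstein metrics form an infinite dimensional manifold, and generic properties of their boundary data were studied by An and Huang \cite{AH}. Local modifications are not available in this class, even approximately, because the Einstein equation has the unique continuation property and passes to limits. We know of no earlier result on the question, even for closed geodesics.

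Our main result (Theorem~\ref{thm:main}) answers it affirmatively. If $\dim M\ge4$ and $\pi_1(M,\partial M)=0$, then for every $\Lambda\in\R$ a generic solution of $\Ric_g=\Lambda g$ is bumpy. With no assumption on $\pi_1$, the same holds among the solutions that have no local Killing field. The statement is false in dimension three.

The proof follows the scheme of Anosov and White: Sard's theorem is applied to prime immersions, and coverings are treated separately. Three difficulties arise.

The first is to find a substitute for local perturbations. In Section~\ref{sec:einstein} we describe the distributions that annihilate all infinitesimal Einstein deformations, by the duality method of Runge approximation \cite{Mal}; compare \cite{Hin} for the Lorentzian equation with sources. It turns out that, along a submanifold of codimension at least two, the Einstein equation imposes only the obvious pointwise constraints. This gives transversality in those codimensions.

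The second is that transversality can fail for hypersurfaces. Along the equator of a round sphere, for instance, the Codazzi equation makes the variation of the mean curvature orthogonal to all Jacobi fields. If the hypersurface encloses a region, there may also be nonlocal obstructions. We therefore replace transversality with a second order condition (Section~\ref{sec:abstract}), which we verify by concentrating a high frequency Einstein deformation at a point of the hypersurface. The Riccati equation shows that its quadratic effect on the mean curvature has a definite sign (Subsection~\ref{sub:waves}). The use of oscillating solutions when transversality fails is due, in other problems, to Henry \cite{Hen}. Our solutions resemble the singular solutions of \cite{Ale}, and their effect is a Riemannian analogue of the energy of gravitational waves \cite{Isa}.

The third concerns coverings. The usual way to remove their Jacobi fields is to add a scalar potential to the Jacobi operator while keeping the induced geometry fixed. The Einstein equation forbids exactly this. In Subsection~\ref{sub:cov} we perturb instead the trace-free curvature for geodesics, the normal connection in the intermediate dimensions, and the induced metric for hypersurfaces.

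Finally, Section~\ref{sec:further} treats the length spectrum and complete Poincar\'e--Einstein metrics. In Appendix~\ref{sec:app} we show that local Killing fields are not generic, a counterpart of a result of Beig, Chru\'sciel and Schoen on vacuum initial data \cite{BCS}.

\section{Genericity without transversality}\label{sec:abstract}

Let $\cV$ be a finite dimensional vector space, let $A\subset\cV\times\R^\ell$ be open, and let $f:A\to\R^\ell$ be smooth.

\begin{defin}
The map $f$ is \emph{admissible} at $(t,y)\in A$ if, for every unit vector $J\in\R^\ell$, either $\partial_t\langle J,f\rangle(t,y)\ne0$, or the Hessian $\partial_t^2\langle J,f\rangle(t,y)$ has rank at least $2\ell$.
\end{defin}

This alternative is an open condition on $(t,y,J)$. At $t=0$, it holds for $f$ if it holds after restricting $t$ to a subspace of $\cV$.

\begin{prop}\label{thm:sard}
If $f$ is admissible at every point of $A$, then $0$ is a regular value of $f(t,\cdot)$ for almost every $t$.
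\end{prop}

\begin{proof}
Let $C\subset A\times S^{\ell-1}$ be the set where $\partial_t\langle J,f\rangle=0$. Near each of its points, $2\ell$ of these equations have independent differentials. Hence $C$ is covered by countably many submanifolds of dimension $\dim\cV-1$, and its projection to $\cV$ has measure zero. For $t$ outside this projection, all the points $(t,y)\in A$ lie in the open set where $\partial_tf$ is onto. In that open set $f^{-1}(0)$ is a manifold, and we conclude by applying Sard's theorem to its projection to $\cV$.
\end{proof}

\section{The Einstein deformation problem}\label{sec:einstein}

\subsection{The linearized equation}
Throughout, $M$ is a compact connected manifold of dimension $n\ge4$, with nonempty boundary and interior $M^\circ$. The condition $\pi_1(M,\partial M)=0$ means that $\partial M$ is connected and $\pi_1(\partial M)\to\pi_1(M)$ is onto. Fix $\Lambda\in\R$, and let $\cE$ be the set of smooth Riemannian metrics on $M$ such that
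\[E(g):=\Ric_g-\Lambda g=0.\]
With the $C^\infty$-topology, $\cE$ is separable and completely metrizable. A subset is \emph{generic} if it contains a countable intersection of open dense sets. Einstein metrics are real analytic in the interior, in harmonic coordinates \cite{DK}. We denote by $\cE^*$ the set of $g\in\cE$ such that no open subset of $M^\circ$ carries a nonzero Killing field.

Given an Einstein metric $g$, set
\[\bar h=h-\tfrac12(\tr h)g,\qquad \beta h=-\dv\bar h,\qquad\delta^*X=\tfrac12L_Xg,\]
and let $\cL$ be the derivative of $E$ at $g$. With $P=\nabla^*\nabla-2\mathring R$ and $D=\nabla^*\nabla-\Lambda$, one has the standard identities \cite{Bes}
\begin{equation}\label{eq:id}
\cL=\tfrac12P-\delta^*\beta,\quad\cL\delta^*=0,\quad\beta\cL=0,\quad2\beta\delta^*=D,\quad\beta P=D\beta.
\end{equation}
Symmetric tensors will act as distributions through the pairing $[k,h]=\int\langle k,\bar h\rangle$. For this pairing $\cL$ and $P$ are formally self-adjoint, and $\beta$ is the adjoint of $\delta^*$.

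\begin{lem}\label{thm:cont}
Let $k$ be an analytic symmetric tensor on an open subset $U$ of an Einstein manifold. Then every germ of solution of $\delta^*X=k$ can be continued along every path in $U$.
\end{lem}

\begin{proof}
We argue as in \cite{Nom}. If $\omega$ is the skew part of $\nabla X$, then
\begin{equation}\label{eq:prol}
\nabla X=k+\omega,\qquad\nabla_i\omega_{jl}=\nabla_jk_{il}-\nabla_lk_{ij}+(R*X)_{ijl},
\end{equation}
where $R*X$ is a contraction of the curvature with $X$. These equations say that $(X,\omega,1)$ is parallel for an analytic linear connection. Radial parallel transport in an analytic coordinate ball extends a parallel germ to an analytic section. This section is parallel on an open set, hence on the whole ball.
\end{proof}

Taking $k=0$, we see that $g\notin\cE^*$ if and only if a fixed coordinate ball carries a nonzero Killing field. Normalized solutions of \eqref{eq:prol} subconverge when the metrics converge. Hence $\cE^*$ is open in $\cE$.

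\subsection{Families of Einstein metrics}
Let us call $g\in\cE$ \emph{extendable} if it extends to an Einstein metric on a manifold $N$ obtained by attaching an open collar to $M$. Extendable metrics are dense in $\cE$: it suffices to pull back by the flow of an inward pointing vector field for a short time.

For the rest of this section $g$ is extendable. Let $M_1\subset N$ be the union of $M$ and a closed half of the collar, and set
\[\cZ=\{h\in C^\infty(M_1):\cL h=0\}.\]
An analytic elliptic operator on a connected noncompact manifold is onto on distributions \cite{Mal}. We apply this to $D$ on $N$. By elliptic regularity, $D$ is then also onto on $C^\infty(M_1)$, and from $H^{s+2}(M_1)$ to $H^s(M_1)$.

\begin{lem}\label{thm:range}
There is a finite dimensional space $F$ of smooth tensors with the following property. If $S\in H^s(M_1)$, $s>n$, and $\beta S=0$, then $\cL h-S\in F$ for some $h\in H^{s+2}(M_1)$, which is smooth if $S$ is. In particular, $\cL$ has closed range in $C^\infty(M_1)$.
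\end{lem}

\begin{proof}
Consider the equation $Ph=2S$, with the conditions that $\beta h$ and the tangential part of $\bar h$ vanish on $\partial M_1$. This boundary value problem is elliptic. Indeed, a decaying solution of the model problem on a half-space with normal $\nu$ has the form $\bar h=(\nu\otimes Y+Y\otimes\nu)e^{i\zeta\cdot z}$, with $\zeta\cdot\zeta=0$ and $\nu\cdot\zeta\ne0$. The remaining condition reads $(Y\cdot\zeta)\nu+(\nu\cdot\zeta)Y=0$. Contracting with $\zeta$ gives $Y\cdot\zeta=0$, and so $Y=0$.

Hence we can solve $Ph=2S+S_1$, $\beta h|_{\partial M_1}=b_1$, with $(S_1,b_1)$ in a fixed finite dimensional space of smooth data. Since $D\beta h=\beta S_1$, the form $\beta h$ also lies in a fixed finite dimensional space of smooth sections. So does $\cL h-S=\frac12S_1-\delta^*\beta h$. Finally, $\cL(C^\infty)$ has finite codimension in the Fr\'echet space $\ker\beta$, so it is closed by the open mapping theorem.
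\end{proof}

For a compact set $K\subset M^\circ$, let $U(K)$ be the union of the components of $M^\circ\setminus K$ that are adjacent to $\partial M$.

\begin{lem}\label{thm:pot}
Assume that $g\in\cE^*$, or that $\pi_1(M,\partial M)=0$ and $K$ has at most one point. Let $T$ be a distribution supported in $K$ that annihilates $\cZ$. Then there are a distribution $k$ on $M^\circ$ and a smooth vector field $X$ on $U(K)$ such that
\[\beta k=0,\qquad\cL k=\tfrac12Pk=T,\qquad k=\delta^*X\ \text{ on }U(K).\]
\end{lem}

\begin{proof}
By Lemma~\ref{thm:range} and the Hahn--Banach theorem, $T=\cL k_0$ for a distribution $k_0$ on $N$ supported in $M_1$. Solve $DY=2\beta k_0$ and set $k=k_0-\delta^*Y$. Then $\beta k=0$ and $Pk=2T$, so $k$ is analytic outside $K$. Outside $M_1$, the field $X=-Y$ solves $\delta^*X=k$, and we continue it by Lemma~\ref{thm:cont}. The continuation is single valued. In the first case this is because local solutions are unique. In the second, it is because $\pi_1(N\setminus M_1)\to\pi_1(N\setminus K)$ is onto.
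\end{proof}

The next statement is the form of Anderson's structure theorem \cite{And} that we need.

\begin{prop}\label{thm:fam}
Assume that $g\in\cE^*$ or that $\pi_1(M,\partial M)=0$. There is a map $h\mapsto g_h$ with values in the extendable metrics, defined and smooth near $0$ on every finite dimensional subspace of $\cZ$, such that $g_0=g$ and $\frac d{dt}\big|_{t=0}g_{th}=h$.
\end{prop}

\begin{proof}
First, $\cL:H^{s+2}\to H^s\cap\ker\beta$ is onto. By Lemma~\ref{thm:range}, it suffices to show that a distribution $k_0$ supported in $M_1$, with $\cL k_0=0$, annihilates every smooth $S$ such that $\beta S=0$ on $M_1$. The previous proof with $K=\emptyset$ gives $k_0=\delta^*(X+Y)$, where $X+Y$ is supported in $M_1$. Thus $[k_0,S]=\langle X+Y,\beta S\rangle$. This is zero because $\beta S$ vanishes to infinite order on $M_1$ \cite[Theorem~2.3.3]{Hor}.

Let $\Pi$ be the orthogonal projection of $H^s$ onto $\ker\beta$. Since $\cL\delta^*=0$ and $\beta\delta^*$ is onto, the map $g'\mapsto\big(\Pi E(g'),\beta(g'-g)\big)$ is a submersion at $g$. Near $g$, its zero set is a Hilbert manifold $\mathcal S\subset H^{s+2}(M_1)$ tangent to $\ker\cL\cap\ker\beta$. For $g'\in\mathcal S$, the tensor $E(g')$ is orthogonal to the kernel of the surjective operator $\beta$, and $\beta_{g'}E(g')=0$ by the Bianchi identity. Hence
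\[\|E(g')\|_{H^s}\le C\|(\beta-\beta_{g'})E(g')\|_{H^{s-1}}\le C'\|g'-g\|_{H^{s+2}}\|E(g')\|_{H^s},\]
and $E(g')=0$ for $g'$ near $g$. The elements of $\mathcal S$ solve the elliptic system $E(g')+\delta^*\beta(g'-g)=0$, so smooth families in $\mathcal S$ are jointly smooth in the interior of $M_1$.

Let $\chi$ be a parametrization of $\mathcal S$ by its tangent space, with derivative the identity at $0$. For $h\in\cZ$ choose a smooth field $X_h$, linear in $h$, with $\beta(h-L_{X_h}g)=0$. Define $g_h$ near $M$ as the pull-back of $\chi(h-L_{X_h}g)$ by the time one map of $X_h$.
\end{proof}

From now on, the space $\cZ$ will enter only through Lemma~\ref{thm:pot} and Proposition~\ref{thm:fam}.

\subsection{Two substitutes for local perturbations}

\begin{prop}\label{thm:domain}
Let $g\in\cE^*$, and let $\Omega\subset M^\circ$ be a compact smooth domain with $U(\Omega)=M^\circ\setminus\Omega$.
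\begin{itemize}
\item[(a)] Let $s\in\{0,1\}$ and $1<q<\infty$. If $T\in W^{s-2,q}$ is supported in $\Omega$ and annihilates $\cZ$, then $T=\cL k$ with $k\in W^{s,q}$ supported in $\Omega$.
\item[(b)] There is a bounded operator $\mathcal R:L^2(\Omega)\to H^2(\Omega)$ such that, for all $h\in H^2(\Omega)$, the tensor $h-\mathcal R\cL h$ lies in the closure of $\cZ$ in $H^2(\Omega)$.
\end{itemize}
\end{prop}

\begin{proof}
Take $k$ and $X$ from Lemma~\ref{thm:pot}. By ellipticity, $k\in W^{s,q}_{\rm loc}$. Korn's inequality shows that $X$ is of class $W^{1,q}$ up to $\partial\Omega$. If $s=1$, then \eqref{eq:prol} shows that it is of class $W^{2,q}$. Extend $X$ into $\Omega$ in the same class and replace $k$ with $k-\delta^*X$. This proves (a).

The dual of $H^2(\Omega)$ consists of the $H^{-2}$ distributions supported in $\Omega$. By (a), the range of the adjoint of $\cL:H^2(\Omega)\to L^2(\Omega)$ is exactly the annihilator of $\cZ$. So this operator has closed range, and its kernel is the closure of $\cZ$. Take for $\mathcal R$ its generalized inverse.
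\end{proof}

A distribution supported in a submanifold has \emph{transversal order} at most $j$ if it annihilates the test tensors whose $j$-jet vanishes along the submanifold. For $j<0$ this means that it is zero.

\begin{prop}\label{thm:thin}
Let $g$, $K$ and $T$ be as in Lemma~\ref{thm:pot}, with $M^\circ\setminus K$ connected. Let $B$ be a small Fermi coordinate box around a point near which $K$ is a submanifold of codimension at least two. If $T$ has transversal order at most $j$ in $B$, then in $B$ one has $T=\cL\kappa$, where $\kappa$ is supported in $K$ and has transversal order at most $j-2$.

In particular, $T(h)=0$ if $h$ is supported in $B$ and the $(j-2)$-jet of $\cL h$ vanishes along $K$. If $j\le1$, then $T=0$ in $B$.
\end{prop}

\begin{proof}
Let $(x,y)$ be the coordinates, with $K\cap B=\{y=0\}$, and take $k$ and $X$ from Lemma~\ref{thm:pot}. The distribution $k$ solves $Pk=0$ outside $K$, so by interior estimates $k$ and $\nabla k$ are bounded by a power of $1/|y|$. Integrating \eqref{eq:prol} along normal rays gives the same for $X$. Thus $X$ extends to a distribution on $B$. Then $\kappa=k-\delta^*X$ is supported in $K$, and $\cL\kappa=T$.

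Write $\kappa=\sum_{|\alpha|\le i}\kappa_\alpha(x)\,\partial_y^\alpha\delta(y)$ in an adapted orthonormal frame. Let $\sigma(\xi)=\sum_{|\alpha|=i}\kappa_\alpha\xi^\alpha$, a polynomial in the normal covector $\xi$ with distributional coefficients. If $i>j-2$, the terms of order $i+2$ in $\cL\kappa$ vanish. By \eqref{eq:id}, this means
\[|\xi|^2\sigma(\xi)=\xi\otimes V(\xi)+V(\xi)\otimes\xi,\qquad V(\xi)=\bar\sigma(\xi)\xi.\]
So $V$ vanishes at all complex $\xi\ne0$ with $\xi\cdot\xi=0$. In two or more variables the polynomial $|\xi|^2$ has no repeated factor, and therefore $V=|\xi|^2Z$ with $Z$ polynomial. Thus $\sigma=\xi\otimes Z+Z\otimes\xi$. Subtracting $2\delta^*\big(Z(\partial_y)\delta(y)\big)$ from $\kappa$ lowers $i$ without changing $\cL\kappa$. We repeat this until $i\le j-2$ or $\kappa=0$.
\end{proof}

\section{The minimal submanifold problem}\label{sec:minimal}

\subsection{Nondegenerate minimal immersions}
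Let $g\in\cE$, and let $\phi:\Sigma\to M^\circ$ be a minimal immersion of a closed connected manifold of dimension $d$, $1\le d\le n-1$. For a metric $g'$ near $g$ and a small normal field $u$, let $H(g',u)$ be minus the $g'$-mean curvature vector of the graph $\exp u$, regarded as a normal field along $\phi$. For hypersurfaces we make this identification through the unit normals, so that $H$ is locally the scalar mean curvature.

The derivative of $H$ in $u$ at $(g,0)$ is the Jacobi operator
\[LJ=\nabla^*\nabla J-\sum_i\big(R(J,e_i)e_i\big)^\perp-\sum_{i,j}\langle A_{ij},J\rangle A_{ij}.\]
Here $\nabla$ is the normal connection, $A$ is the second fundamental form and $(e_i)$ is an orthonormal tangent frame. The derivative in the metric satisfies, for normal $\nu$,
\begin{equation}\label{eq:Hprime}
\langle H'(h),\nu\rangle=\sum_i\Big(\tfrac12(\nabla_\nu h)(e_i,e_i)-(\nabla_{e_i}h)(e_i,\nu)\Big)+\text{terms of order zero}.
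\end{equation}
We denote by $G$ the inverse of $L$ on $(\ker L)^\perp$, extended by zero on $\ker L$. The immersion is \emph{nondegenerate} if $\ker L=0$, and $g$ is \emph{bumpy} if this holds for all $\Sigma$ and $\phi$.

A point $x\in\Sigma$ is \emph{injective} if $\phi^{-1}(\phi(x))=\{x\}$, and $\phi$ is \emph{prime} if it has an injective point. This is a $C^1$-open condition. Minimal submanifolds of $g$ are analytic, so identifying the points of $\Sigma$ that define the same germ of submanifold gives a finite covering. It follows that every minimal immersion is a finite covering of a prime one. It also follows that the noninjective points of a prime one form a closed set of measure zero. Likewise, the zero set of a nonzero Jacobi field has measure zero.

\subsection{Waves along a hypersurface}\label{sub:waves}
In this subsection $g\in\cE^*$ is extendable, $\phi$ is prime and $d=n-1$. Call $x\in\Sigma$ \emph{accessible} if it is injective and $\phi(x)$ lies in the closure of $U=U(\phi(\Sigma))$.

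There are accessible points outside any closed set $Z\subset\Sigma$ of measure zero. Indeed, we may assume that $Z$ contains the noninjective points. The set $\phi(Z)$ has zero $(n-1)$-dimensional measure, so its complement is connected. A path in this complement from $U$ to $\phi(\Sigma\setminus Z)$ first meets $\phi(\Sigma)$ at an accessible point.

Fix an accessible point $x$ and let $p=\phi(x)$. Remove from $M$ a collar of $\partial M$, together with a thin tube in $U$ that joins the collar to $p$ and has a rounded tip tangent to $\phi(\Sigma)$ at $p$. This leaves a domain $\Omega$ as in Proposition~\ref{thm:domain}, with
\[\phi(\Sigma)\subset\Omega,\qquad\phi(\Sigma)\cap\partial\Omega=\{p\}.\]
Take normal coordinates $z$ centered at $p$, such that the last basis vector $e_n$ is the outer normal of $\Omega$. Near $x$ we orient the normal bundle by $e_n$.

For $\xi\in\R^3$ set $v(\xi)=(\xi_2,-\xi_1,0)$ and $v'(\xi)=\xi\times v(\xi)$. Since $n\ge4$, we may regard these as vectors in the hyperplane $\{z_n=0\}$. A \emph{profile} is a tensor
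\[\eta=(v\otimes v'+v'\otimes v)(\partial_1,\partial_2,\partial_3)\,\psi,\]
where $\psi$ is a finite linear combination of the functions $\partial_1^j|z-e_n|^{2-n}$, $j\ge0$. Profiles form an infinite dimensional space. Outside the pole $e_n$ they are harmonic, trace-free and divergence-free for the flat metric, and they have no $dz_n$ component. At infinity, $\partial^\alpha\eta=O(|z|^{-n-1-|\alpha|})$. If $\eta\ne0$, then harmonicity and decay imply that $\partial_n\eta\not\equiv0$ on $\{z_n<0\}$, and that $\eta$ is not constant on $\{z_n=0\}$.

Let $\eta_\eps$ be $\eta(z/\eps)$ multiplied by a fixed cutoff function equal to $1$ near $p$. For small $\eps$ the pole has distance at least $\eps/2$ from $\Omega$. So on $\Omega$ we have
\begin{equation}\label{eq:decay}
|\partial^\alpha\eta_\eps|\le C(\eps+|z|)^{-|\alpha|}\,b_\eps,\qquad b_\eps=(1+|z|/\eps)^{-n-1}.
\end{equation}

\begin{lem}\label{thm:waves}
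There are tensors $h_\eps=\eta_\eps+c_\eps\in\cZ$ such that, with $u_\eps=-GH'(h_\eps)$,
\begin{equation}\label{eq:est}
\begin{aligned}
\|c_\eps\|_{H^2(\Omega)}&=O(\eps^{n/2}),&\|c_\eps\|_{H^1(\Omega)}&=o(\eps^{n/2}),\\
\|u_\eps\|_{H^2(\Sigma)}&=O(\eps^{(n-1)/2}),&\|u_\eps\|_{H^1(\Sigma)}&=o(\eps^{(n-1)/2}).
\end{aligned}
\end{equation}
On a finite dimensional space of profiles, $h_\eps$ can be chosen linear in $\eta$.
\end{lem}

\begin{proof}
A profile solves the flat linearized equation. In normal coordinates, the coefficients of $\cL$ of order $j$ differ from the flat ones by $O(|z|^j)$. So $|\cL\eta_\eps|\le Cb_\eps$, and $\eps^{-n/2}\cL\eta_\eps$ is bounded and tends weakly to zero in $L^2(\Omega)$. By Proposition~\ref{thm:domain}(b), we can choose $h_\eps\in\cZ$ within $\eps^n$ of $\eta_\eps-\mathcal R\cL\eta_\eps$ in $H^2(\Omega)$. Rellich's theorem gives the first line of \eqref{eq:est}.

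At the point $z$, the tangent space of $\phi(\Sigma)$ makes an angle $O(|z|)$ with $\{z_n=0\}$. Since $\eta$ is trace-free and has no $dz_n$ component, \eqref{eq:Hprime} gives $|H'(\eta_\eps)|\le Cb_\eps$. By the trace theorem, $\|H'(c_\eps)\|_{L^2(\Sigma)}=O(\eps^{n/2})$. Hence $\eps^{-(n-1)/2}H'(h_\eps)$ is bounded and tends weakly to zero in $L^2(\Sigma)$, which gives the second line. For the last assertion, make these choices on a basis.
\end{proof}

Given a smooth normal field $w$ and a smooth symmetric tensor $S$ on $\Sigma$, set
\[T_{w,S}(h)=\int_\Sigma\big(wH'(h)+\langle S,\phi^*h\rangle\big).\]
For $h\in\cZ$, let $h''$ and $H''(h,u)$ be the second derivatives at $t=0$ of $g_{th}$ and of $H(g+th,tu)$. Define the quadratic form
\[q_{w,S}(h)=T_{w,S}(h'')+\int_\Sigma w\,H''\big(h,-GH'(h)\big).\]

\begin{prop}\label{thm:key}
If $T_{w,S}$ annihilates $\cZ$, then
\[\lim_{\eps\to0}\eps^{2-n}q_{w,S}(h_\eps)=-\tfrac12\,w(x)\int_{z_n<0}|\partial_n\eta|^2\,dz.\]
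\end{prop}

\begin{proof}
Write $T=T_{w,S}$, $h=h_\eps$ and $u=u_\eps$. Let $r$ denote the signed distance in local Fermi coordinates along $\Sigma$. By \eqref{eq:decay} and \eqref{eq:est},
\begin{equation}\label{eq:trace}
\|h\|_{L^2(\Sigma)}=O(\eps^{(n-1)/2}),\qquad\|\nabla h\|_{L^2(\Sigma)}=O(\eps^{(n-3)/2}),
\end{equation}
where $\nabla h$ includes the normal derivative. For any symmetric tensor $f$ one has
\begin{equation}\label{eq:rr}
(\cL f)(\partial_r,\partial_r)=-\tfrac12\partial_r^2\tr_\Sigma f+\cdots,
\end{equation}
where $\tr_\Sigma$ is the trace along the level sets of $r$, and the omitted terms contain at most one derivative in $r$.

\emph{Step 1: the terms containing $u$.}
The mean curvature of a graph is linear in $\partial^2u$, with coefficients depending on $\partial u$ and on the metric at the points of the graph. Its remaining terms also involve the first derivatives of the metric there. Thus $H''(h,u)-H''(h,0)$ is a sum of three kinds of terms:
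\begin{itemize}
\item products of $u$ or $\partial u$ with one of $u$, $\partial u$, $\partial^2u$, $h$, $\nabla h$;
\item products of $h$ and $\partial^2u$;
\item products of $u$ with $\partial_r^2\tr_\Sigma h$, or with a tangential derivative of $\nabla h$.
\end{itemize}
Since $\cL h=0$, we can eliminate $\partial_r^2\tr_\Sigma h$ by \eqref{eq:rr}. After multiplying by $w$ and integrating the last terms by parts on $\Sigma$, we see from \eqref{eq:est} and \eqref{eq:trace} that every term contributes $o(\eps^{n-2})$.

The remaining term $H''(h,0)$ is a sum of products of $h$ with $h$ or $\nabla h$. Replacing $h$ with $\eta_\eps$ changes its integral by $O(\eps^{n-3/2})$. Rescaling by $\eps$ now gives
\begin{equation}\label{eq:first}
\eps^{2-n}\int_\Sigma wH''(h,u)\longrightarrow w(x)\int_{z_n=0}H_0''.
\end{equation}
Here $H_0''$ is the second derivative at $t=0$ of the mean curvature of the level sets of $z_n$, for the metric $|dz|^2+t\eta$.

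\emph{Step 2: a potential for $T$.}
Cover $\Sigma$ by small Fermi charts whose halves $\{r\le0\}$ lie in $\Omega$. Take cutoff functions $\chi_a$ in these charts that restrict to a partition of unity on $\Sigma$. Assume that one of them equals $1$ near $p$, and that the others vanish near $p$. In each chart regard $w$ as a function independent of $r$. Define a bounded tensor $k_0$, supported in $\Omega$, by
\[[k_0,f]=-\sum_a\int_{r<0}\chi_a\,w\,f(\partial_r,\partial_r).\]
Integrate $[k_0,\cL f]$ by parts. By \eqref{eq:rr}, the only boundary term containing a normal derivative of $f$ is $\frac12\int_\Sigma w\,\partial_r\tr_\Sigma f$. By \eqref{eq:Hprime}, the same term occurs in $T(f)$. Tangential derivatives can be integrated by parts on $\Sigma$. Hence $T-\cL k_0$ is the sum of a bounded density on $\Sigma$ and a bounded density on $\Omega$.

This distribution annihilates $\cZ$, and by the trace theorem it lies in $W^{-1,2n}$. By Proposition~\ref{thm:domain}(a), it equals $\cL k_1$ with $k_1\in W^{1,2n}$ supported in $\Omega$. In particular $k_1$ is continuous and $k_1(p)=0$. So $T=\cL k$, where $k=k_0+k_1$ is bounded and supported in $\Omega$. As $\eps\to0$, the tensor $\bar k(\eps z)$ tends to $-w(x)\,dz_n^2$ if $z_n<0$, and to $0$ if $z_n>0$.

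\emph{Step 3: the limit.}
Differentiating $E(g_{th})=0$ twice gives $\cL h''=-E''(h,h)$. Therefore $T(h'')=-[k,E''(h,h)]$. The tensor $E''(h,h)$ is a sum of products $h*\nabla^2h$, $\nabla h*\nabla h$ and $h*h$. By \eqref{eq:decay} and \eqref{eq:est}, replacing $h$ with $\eta_\eps$ changes it by $o(\eps^{n-2})$ in $L^1(\Omega)$. By rescaling and dominated convergence,
\[\eps^{2-n}T(h'')\longrightarrow w(x)\int_{z_n<0}\Ric''_{nn},\]
where $\Ric''$ is the second derivative of the Ricci tensor of $|dz|^2+t\eta$.

For all these metrics $z_n$ is a distance function. The Riccati equation $\Ric_{nn}=-\partial_nH-|A|^2$ for its level sets gives
\[\Ric_{nn}''=-\partial_nH_0''-\tfrac12|\partial_n\eta|^2.\]
After integration, the first term cancels \eqref{eq:first}, and the proof is complete.
\end{proof}

\subsection{Prime immersions}
Fix an auxiliary metric on $M$. By a \emph{cell} we mean the set $\cN$ of normal graphs of $C^3$-norm at most $\rho$ over a fixed smooth immersion $\Sigma\to M^\circ$. We require that all these graphs be prime immersions with values in a compact subset of $M^\circ$. By second countability, there are countably many cells whose union contains all prime immersions, up to reparametrization.

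If $g_j\to g$ and $\phi_j\in\cN$ is $g_j$-minimal, then by elliptic estimates a subsequence converges smoothly to a $g$-minimal element of $\cN$. Hence the set
\[\cO(\cN)=\{g\in\cE^*:\text{all $g$-minimal elements of $\cN$ are nondegenerate}\}\]
is open.

\begin{prop}[Bumpy metric theorem for prime immersions]\label{thm:prime}
For every cell $\cN$, the set $\cO(\cN)$ is dense in $\cE^*$.
\end{prop}

\begin{proof}
Let $g\in\cE^*$ be extendable, and let $\phi\in\cN$ be $g$-minimal. For $g'$ near $g$ and small $y\in\ker L$, the implicit function theorem gives a unique small $v(g',y)\perp\ker L$ such that $H\big(g',y+v(g',y)\big)\in\ker L$. Set
\[f(h,y)=H\big(g_h,y+v(g_h,y)\big)\in\ker L.\]
The $g_h$-minimal immersions near $\phi$ correspond to the zeros of $f(h,\cdot)$, and the nondegenerate ones to the regular zeros.

Fix a unit vector $J\in\ker L$. The derivative of $\langle J,f\rangle$ in $h$ at $(0,0)$ is
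\[T(h)=\int_\Sigma\langle J,H'(h)\rangle.\]
We claim that either $T$ does not annihilate $\cZ$, or the Hessian of $\langle J,f\rangle$ in $h$ has infinite rank on $\cZ$.

Suppose that $d\le n-2$. Then $\phi(\Sigma)$ has connected complement. Near the image of an injective point where $J\ne0$, formula \eqref{eq:Hprime} shows that $T$ is nonzero and has transversal order one. By Proposition~\ref{thm:thin}, it cannot annihilate $\cZ$.

Suppose that $d=n-1$ and that $T=T_{J,0}$ annihilates $\cZ$. The derivative of $v(g_{th},0)$ at $t=0$ is $-GH'(h)$. Its second derivative does not contribute to the Hessian, because $LJ=0$. So the Hessian is $q_{J,0}$. Choose an accessible point $x$ with $J(x)\ne0$. Given any finite dimensional space of profiles, Proposition~\ref{thm:key} shows that the form $\eta\mapsto q_{J,0}(h_\eps)$ is definite on it for small $\eps$. This proves the claim.

Since the unit sphere of $\ker L$ is compact, there is a finite dimensional space $\cV_\phi\subset\cZ$ on which $f$ is admissible at $(0,0)$. It is then admissible at $(0,y)$ for all $y$ in a closed ball around $0$. The $g$-minimal elements of $\cN$ form a compact set, which is covered by the neighborhoods corresponding to the interiors of finitely many of these balls. Let $\cV$ be the sum of the corresponding spaces $\cV_\phi$. For small $h\in\cV$, the finitely many maps $f$ remain admissible on their balls, and their zeros account for all $g_h$-minimal elements of $\cN$. By Proposition~\ref{thm:sard}, $g_h\in\cO(\cN)$ for almost every small $h\in\cV$.
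\end{proof}

\subsection{Coverings}\label{sub:cov}
Let $g\in\cE^*$ be extendable, let $\phi$ be prime and nondegenerate, and let $\pi:\widetilde\Sigma\to\Sigma$ be a finite connected covering. For every metric $g'$ near $g$, Einstein or not, there is a unique $g'$-minimal graph $\phi(g')$ near $\phi$. It is prime and nondegenerate. We will show that the following assumption leads to a contradiction:
\begin{itemize}
\item[$(*)$] the nullity of $\phi(g')\circ\pi$ is a positive constant for $g'\in\cE$ near $g$.
\end{itemize}

For a curve of metrics $g_t$ through $g$, let $Q_t$ be the index form of $\phi(g_t)\circ\pi$. We identify the normal bundles by smoothly varying isometries. Primes denote derivatives at $t=0$, and $L'$ is defined by $Q'(J,V)=\int\langle L'J,V\rangle$. Let $\widetilde G$ be the analogue of $G$ on $\widetilde\Sigma$.

Under $(*)$, along $g_t=g_{th}$ every Jacobi field $J$ on $\widetilde\Sigma$ extends to a smooth family $J_t$ with $Q_t(J_t,\cdot)=0$. Differentiating this identity twice gives
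\begin{equation}\label{eq:const}
Q'(J,J)=0,\qquad Q''(J,J)=2\int_{\widetilde\Sigma}\langle\widetilde GL'J,L'J\rangle.
\end{equation}

Suppose first that $d\le n-2$. Let $B$ be a box as in Proposition~\ref{thm:thin}, with coordinates $(x,y)$, around the image of an injective point. Call a tensor $h$ supported in $B$ \emph{allowed} if $\cL h=0$ at the points of $\phi(\Sigma)$. Proposition~\ref{thm:thin} with $j=2$ says the following.
\begin{itemize}
\item[$(**)$] A continuous linear functional of the $2$-jet of $h$ along $\phi$ that vanishes on $\cZ$ also vanishes on the allowed tensors.
\end{itemize}
The number $Q'(J,J)$, computed along $g+th$, is such a functional. So the first identity in \eqref{eq:const} holds for allowed $h$.

To construct allowed tensors, use indices $i,j,l$ for tangent directions and $a,b,c,e$ for normal ones. Adding to $h$ a term quadratic in $y$ does not affect the induced metric, the second fundamental form or the normal connection. As in the expansion of a metric in Fermi coordinates, the three blocks $h_{ij}$, $h_{ia}$, $h_{ab}$ of such a term prescribe independently the variations of the curvature components
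\begin{equation}\label{eq:free}
R_{iabj}+R_{ibaj},\qquad R_{iabc},\qquad R_{abce},
\end{equation}
subject only to the algebraic symmetries of curvature.

\begin{lem}\label{thm:cov1}
Assumption $(*)$ fails if $d=1$.
\end{lem}

\begin{proof}
Let $W$ be a trace-free symmetric endomorphism of the normal bundle, supported in $B$. Choose $h$ quadratic in $y$ so that $R_{1ab1}$ varies by $W_{ab}$, the components $R_{1abc}$ do not vary, and $R_{abce}$ varies by a curvature tensor with Ricci contraction $-W$. The last choice is possible because the normal bundle has rank at least three. Then $h$ is allowed and $L'=-W$. So $\int\langle WJ,J\rangle=0$ for all Jacobi fields $J$ on $\widetilde\Sigma$.

The deck group is cyclic. Hence the space of these fields has a nonzero invariant subspace of dimension at most two, with orthonormal basis $(J_\alpha)$. The tensor $\sum J_\alpha\otimes J_\alpha$ descends to $\Sigma$, and we have shown that it is a multiple of the identity in $B$. Its rank is at most two, so it vanishes in $B$. Then all $J_\alpha$ are zero, a contradiction.
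\end{proof}

\begin{lem}\label{thm:cov2}
Assumption $(*)$ fails if $2\le d\le n-2$.
\end{lem}

\begin{proof}
Let $\omega$ be a $1$-form on $\Sigma$, supported in $B$, with values in the skew endomorphisms of the normal bundle. Consider a tensor supported in $B$ whose only components near $y=0$ are $h_{ia}=(\omega(e_i)y)_a$. It vanishes on $\Sigma$. To first order it leaves the second fundamental form fixed, and it changes the normal connection by $\omega$. By the Gauss equation, the purely tangential components of the curvature do not vary.

Add a quadratic term so that the first and third groups in \eqref{eq:free} do not vary either. Then $\Ric_{ij}$ and $\Ric_{ab}$ do not vary. The codimension is at least two, so the contraction of the second group is arbitrary, and we use it to cancel the variation of $\Ric_{ia}$. We obtain an allowed tensor $h_\omega$ that changes the Jacobi operator only through the connection:
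\[\int\langle L'J,V\rangle=\int\big(\langle\omega J,\nabla V\rangle+\langle\nabla J,\omega V\rangle\big).\]

For any metric $g'$ near $g$, consider the eigenvalues of the Jacobi operator of $\phi(g')\circ\pi$ that are close to zero. Let $(J_\alpha)$ be an orthonormal basis of the sum of their eigenspaces. Define a $1$-form $\mu(g')$ on $\Sigma$, with skew values, by
\[\int_\Sigma\langle\omega,\mu(g')\rangle=\sum_\alpha\int_{\widetilde\Sigma}\langle\omega J_\alpha,\nabla J_\alpha\rangle\quad\text{for all skew-valued }\omega.\]
It is independent of the basis and depends smoothly on $g'$. The first identity in \eqref{eq:const}, applied to the tensors $h_\omega$, shows that $\mu(g)=0$ near each injective point. So $\mu(g)=0$. The same argument applies at $g_{th}$, for $h\in\cZ$ and small $t$, since $(*)$ holds there too. Hence the derivative $\mu'(h)$ vanishes for all $h\in\cZ$.

This derivative depends only on the $2$-jet of $h$ along $\phi$. By $(**)$, we get $\int\langle\omega,\mu'(h_\omega)\rangle=0$. Along $g+th_\omega$ we may choose the basis so that $J_\alpha'=-\widetilde GL'J_\alpha$. The last identity then becomes
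\begin{equation}\label{eq:dia}
\sum_\alpha\int|\omega J_\alpha|^2=\sum_\alpha\int\langle\widetilde GL'J_\alpha,L'J_\alpha\rangle.
\end{equation}

Since $d\ge2$ and $n-d\ge2$, there is a skew-valued form $\omega_0$, supported in $B$, with $\omega_0(\nabla x_1)=0$ and $\omega_0J_1\not\equiv0$. Take $\omega=\cos(\lambda x_1)\,\omega_0$. Then
\[L'J_\alpha=-(\dv\omega)J_\alpha-2\sum_i\omega(e_i)\nabla_{e_i}J_\alpha\]
is $\cos(\lambda x_1)$ times a fixed section, so it tends weakly to zero as $\lambda\to\infty$. As $\widetilde G$ is compact, the right side of \eqref{eq:dia} tends to zero. The left side tends to $\frac12\sum\int|\omega_0J_\alpha|^2>0$, a contradiction.
\end{proof}

\begin{lem}\label{thm:cov3}
Assumption $(*)$ fails if $d=n-1$.
\end{lem}

\begin{proof}
Let $\gamma_t$ be the metric induced on $\Sigma$ by $\phi(g_{th})$. The Gauss equation gives $\mathrm{scal}_{\gamma_t}=(n-2)\Lambda-|A|^2$. So $Q_t=Q^{\gamma_t}$, where
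\[Q^\gamma(J,J)=\int_{\widetilde\Sigma}\Big(|dJ|_\gamma^2+\big(\mathrm{scal}_\gamma-(n-1)\Lambda\big)J^2\Big)\,dv_\gamma.\]
Fix a nonzero Jacobi field $J$ on $\widetilde\Sigma$, and set $F(\gamma)=Q^\gamma(J,J)$. The derivative of $F$ at $\gamma_0$ has the form $\theta\mapsto\int_\Sigma\langle S,\theta\rangle$, with $S$ smooth.

Let $u$ and $u''$ be the first two derivatives of the graph function of $\phi(g_{th})$. They satisfy
\[Lu=-H'(h),\qquad Lu''=-H'(h'')-H''(h,u).\]
Moreover,
\[\gamma'=\phi^*h+2uA,\qquad\gamma''=\phi^*h''+2u''A+\tau,\]
where $\tau$ is a sum of products of $u$ or $\partial u$ with one of $u$, $\partial u$, $h$, $\nabla h$. Set $w=-2L^{-1}\langle S,A\rangle$. Then $Q'(J,J)=T_{w,S}(h)$, so $T_{w,S}$ annihilates $\cZ$ by \eqref{eq:const}. Also
\[Q''(J,J)=F''(\gamma',\gamma')+q_{w,S}(h)+\int_\Sigma\langle S,\tau\rangle.\]
Choose an accessible point $x$ such that $J$ is not zero on $\pi^{-1}(x)$, choose a nonzero profile, and take $h=h_\eps$. By Proposition~\ref{thm:key}, \eqref{eq:est} and \eqref{eq:trace}, the last two terms are $O(\eps^{n-2})$.

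For a symmetric tensor $\theta$ on $\Sigma$, put
\[e(\theta)=\|\theta\|_{L^2}+\|\dv\theta\|_{L^2}+\|d\tr\theta\|_{L^2}.\]
The variation formulas for scalar curvature \cite[Chapters~1 and~4]{Bes} give, after integration by parts,
\[\|L'J\|_{H^{-1}}\le Ce(\gamma'),\qquad F''(\theta,\theta)=-\tfrac12\int_{\widetilde\Sigma}J^2|\nabla\theta|^2+O\big(e(\theta)\|\theta\|_{H^1}\big).\]
By \eqref{eq:est}, $\|\gamma'-\phi^*\eta_\eps\|_{H^1}=o(\eps^{(n-1)/2})$. The profile is trace-free and divergence-free along each hyperplane $z_n=\text{const}$. Hence the divergence of $\phi^*\eta_\eps$ and the differential of its trace are $O(b_\eps)$. It follows that $e(\gamma')=O(\eps^{(n-1)/2})$, while $\|\gamma'\|_{H^1}=O(\eps^{(n-3)/2})$. Rescaling gives
\[\eps^{3-n}Q''(J,J)\longrightarrow-\tfrac12\sum_{\pi(\tilde x)=x}J(\tilde x)^2\int_{z_n=0}\ \sum_{i<n}|\partial_i\eta|^2<0.\]
On the other hand, \eqref{eq:const} gives $|Q''(J,J)|\le C\|L'J\|_{H^{-1}}^2=O(\eps^{n-1})$. This is a contradiction.
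\end{proof}

\begin{teo}[Bumpy metric theorem for Einstein metrics]\label{thm:main}
Let $M$ be a compact connected manifold of dimension $n\ge4$ with nonempty boundary, and let $\Lambda\in\R$. Then bumpy metrics are generic in $\cE^*$. If $\pi_1(M,\partial M)=0$, they are generic in the space $\cE$ of all smooth solutions of $\Ric_g=\Lambda g$.
\end{teo}

\begin{proof}
Given a cell $\cN$ and a finite connected covering $\pi$ of its domain, let $\cO(\cN,\pi)$ be the set of $g\in\cE^*$ such that $\phi\circ\pi$ is nondegenerate for all $g$-minimal $\phi\in\cN$. This set is open. The intersection of countably many of these sets consists of bumpy metrics, so it suffices to prove that each one is dense.

By Proposition~\ref{thm:prime}, any nonempty open subset of $\cE^*$ contains a metric $g_0\in\cO(\cN)$. The $g_0$-minimal elements of $\cN$ are isolated, hence finite in number. On a neighborhood $\mathcal U$ of $g_0$, inside the given open set, they continue to prime nondegenerate immersions $\phi_1(g),\dots,\phi_s(g)$. If $\mathcal U$ is small, these include all $g$-minimal elements of $\cN$.

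The nullities of the immersions $\phi_i(g)\circ\pi$ are upper semicontinuous. So they are all locally constant on the nonempty open subset of $\mathcal U$ where their sum is least. Choose an extendable metric $g$ in this subset. By Lemmas~\ref{thm:cov1}, \ref{thm:cov2} and~\ref{thm:cov3}, all the nullities vanish at $g$. Thus $g\in\cO(\cN,\pi)$.

The second assertion follows, since $\cE^*$ is then open and dense in $\cE$ by Proposition~\ref{thm:killing}.
\end{proof}

\begin{cor}
If $\pi_1(M,\partial M)=0$, a generic $g\in\cE$ has at most countably many closed immersed minimal submanifolds in $M^\circ$. If $\Lambda=0$, none of them is a stable two-sided hypersurface.
\end{cor}

\begin{proof}
For a bumpy metric, each cell contains finitely many minimal immersions. If $\Lambda=0$, testing stability with a constant function gives $A=0$, and then the unit normal is a Jacobi field.
\end{proof}

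\begin{rem}
The assumption $n\ge4$ is necessary. Let $M$ be the round $S^3$ with a small ball removed. Every nearby metric with the same Einstein constant has curvature one, so it is induced by an immersion into $S^3$ close to the inclusion. It therefore contains great circles, which are degenerate. By contrast, Theorem~\ref{thm:main} applies to the same domain in $S^n$ for all $n\ge4$.
\end{rem}

\section{Further genericity results for Einstein metrics}\label{sec:further}

Once minimal submanifolds are known to be nondegenerate, they can be followed under perturbations. The next result shows in particular that a generic Einstein metric has simple length spectrum.

\begin{prop}
For generic $g\in\cE^*$, the volumes of the distinct prime closed minimal submanifolds of codimension at least two are linearly independent over $\mathbb Q$.
\end{prop}

\begin{proof}
Let $\phi_1(g),\dots,\phi_s(g)$ be local continuations of distinct prime nondegenerate immersions, and let $c_i$ be nonzero integers. By Theorem~\ref{thm:main} and second countability, it suffices to show that $\sum c_i\operatorname{Vol}_g(\phi_i(g))$ cannot vanish on an open set. If it did, then at an extendable metric of that set the distribution $T(h)=\frac12\sum c_i\int\tr\phi_i^*h$ would annihilate $\cZ$. By analyticity, some point lies on exactly one sheet of the union of the images. Near that point $T$ is nonzero and has transversal order zero. This contradicts Proposition~\ref{thm:thin}.
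\end{proof}

We turn to complete metrics. Let $n\ge4$ be even, and set $m=n-1$ and $\Lambda=-m$. Fix a defining function $\rho$ of $\partial M$. By a \emph{Poincar\'e--Einstein metric} we mean a smooth Einstein metric $g$ on $M^\circ$ such that $\rho^2g$ extends to a $C^2$ metric on $M$ that induces a smooth metric $\gamma$ on $\partial M$. Call it \emph{unobstructed} if $P$ has no $L^2$ kernel. This is the case, for instance, if the sectional curvature is nonpositive \cite{Lee}. We use three known facts.

\begin{itemize}
\item[(i)] If $g_0$ is unobstructed, then $P$ is invertible on $L^2$. The implicit function theorem gives an unobstructed Poincar\'e--Einstein metric $g_\gamma$ for each smooth boundary metric $\gamma$ in a neighborhood $\mathcal U$ of that of $g_0$. It depends smoothly on $\gamma$, both in the interior and as a $C^2$ metric $\rho^2g_\gamma$ on $M$. See \cite[Theorems~A and~C and their proofs]{Lee}.
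\item[(ii)] Near infinity, a Poincar\'e--Einstein metric is isometric to $x^{-2}(dx^2+\gamma_x)$, with $\gamma_x$ smooth up to $x=0$, where it equals $\gamma$ \cite{CDLS}. An $L^2$ solution of $Pk=0$ near infinity is polyhomogeneous \cite{Maz}. The least positive indicial root is $m$, and it gives a leading term $x^{m-2}k_m$ with $k_m$ a trace-free tensor on $\partial M$. The remainder has $g$-norm $O(x^{m+1/2})$.
\item[(iii)] A solution of $\cL k=0$ near infinity with $k(\partial_x,\cdot)=0$ and $|k|_g=o(x^m)$ vanishes there \cite[Th\'eor\`eme~2]{Biq}.
\end{itemize}

\begin{teo}
If $\pi_1(M,\partial M)=0$, then $g_\gamma$ is bumpy for generic $\gamma\in\mathcal U$.
\end{teo}

\begin{proof}
We repeat the proof of Theorem~\ref{thm:main} with $\mathcal U$ in place of $\cE$. Every point of $\mathcal U$ now plays the role of an extendable metric. At $g=g_\gamma$, let $\cZ$ be spanned by the derivatives of $g_\gamma$ in $\gamma$ and by the tensors $\delta^*X$ with $X$ compactly supported. The families of Proposition~\ref{thm:fam} are given by (i), composed with compactly supported diffeomorphisms, which affect neither nondegeneracy nor Killing fields. It remains to prove Lemma~\ref{thm:pot} for this $\cZ$.

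Let $T$ have compact support and annihilate $\cZ$. Then $\beta T=0$. Let $k$ be the solution of $Pk=2T$ that is $L^2$ near infinity. We have $D\beta k=0$, and $D=\nabla^*\nabla+m$ has no $L^2$ kernel. So $\beta k=0$.

Let $h$ be the derivative of $g_\gamma$ in a direction $\dot\gamma$, so that $Ph=2\delta^*\beta h$. Apply Green's formula on the region bounded by $\{x=\eps\}$, with outer normal $\nu$; compare \cite{MP}. This gives
\[2T(h)=\int_{x=\eps}\big(\langle\bar k,\nabla_\nu h\rangle-\langle\nabla_\nu\bar k,h\rangle+2\bar k(\nu,\beta h)\big).\]
Since $\rho^2h$ is $C^2$ on $M$, both $h$ and $\nabla h$ are bounded, and $\nabla_\nu h\to0$ at infinity. By (ii), $\nabla_\nu k=-mk+o(x^m)$ and $\bar k(\nu,\cdot)=o(x^m)$. Letting $\eps\to0$, we obtain
\[0=2T(h)=m\int_{\partial M}\langle k_m,\dot\gamma\rangle.\]
As $\dot\gamma$ is arbitrary, $k_m=0$.

Integrating from $x=0$ along the normal lines, we find a polyhomogeneous field $X$ with $|X|_g=O(x^{m+1/2})$ and $(k-\delta^*X)(\partial_x,\cdot)=0$. By (iii), $k=\delta^*X$ near infinity. We continue $X$ to $U(K)$ exactly as in Lemma~\ref{thm:pot}.
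\end{proof}

\appendix
\section{Genericity of metrics without local Killing fields}\label{sec:app}

\begin{prop}\label{thm:killing}
If $n\ge4$ and $\pi_1(M,\partial M)=0$, then $\cE^*$ is dense in $\cE$.
\end{prop}

\begin{proof}
Let $g$ be extendable and let $p\in M^\circ$. Let $\mathcal W$ be the space of algebraic Weyl tensors on $\R^n$. Let $\mathcal W_1\subset\R^n\otimes\mathcal W$ be the subspace defined by the second Bianchi identity. In an orthonormal frame depending smoothly on the metric, every Einstein metric near $g$ gives a point $(W,\nabla W)(p)\in\mathcal W\oplus\mathcal W_1$.

Given $(W_0,W_1)\in\mathcal W\oplus\mathcal W_1$, the expansion of a metric in normal coordinates provides a tensor $h$, near $p$ a sum of quadratic and cubic terms, that varies $(R,\nabla R)(p)$ by $(W_0,W_1)$. The $1$-jet of $\cL h$ at $p$ vanishes. Apply Proposition~\ref{thm:thin} with $K=\{p\}$ and $j=3$. It shows that every linear functional on $3$-jets at $p$ that vanishes on $\cZ$ also vanishes on $h$. So the $3$-jet of $h$ is that of an element of $\cZ$. Therefore $h\mapsto(W,\nabla W)_{g_h}(p)$ is a submersion at $0$ on a suitable finite dimensional subspace of $\cZ$.

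We have $\dim\mathcal W=\frac1{12}n(n+1)(n+2)(n-3)\ge n+\dim O(n)$. Hence there are $O(n)$-invariant polynomials $I=(I_1,\dots,I_n)$ on $\mathcal W$ whose differentials are independent at some $W_0$. We claim that the polynomial $\Delta(W,W_1)=\det(dI_W\circ W_1)$ is not identically zero.

If $\zeta,e\in\mathbb C^n$ span an isotropic plane, then $(\zeta\wedge e)^{\otimes2}$ lies in $\mathcal W\otimes\mathbb C$, and $\zeta\otimes(\zeta\wedge e)^{\otimes2}$ lies in $\mathcal W_1\otimes\mathbb C$. The tensors $(\zeta\wedge e)^{\otimes2}$ span $\mathcal W\otimes\mathbb C$, because their span is invariant under conjugation and $\mathcal W$ is irreducible under $O(n)$ \cite[Chapter~1]{Bes}. Choose $n$ pairs $(\zeta_j,e_j)$ such that the vectors $dI_{W_0}\big((\zeta_j\wedge e_j)^{\otimes2}\big)$ are independent. After a small rotation of each pair, the $\zeta_j$ are independent too. Then $\Delta(W_0,W_1)\ne0$ for $W_1=\sum\zeta_j\otimes(\zeta_j\wedge e_j)^{\otimes2}$, which proves the claim.

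So there are metrics $g_h$ arbitrarily close to $g$ for which the functions $I_1(W),\dots,I_n(W)$ are local coordinates near $p$. A Killing field defined near $p$ annihilates these functions, and hence vanishes. By Lemma~\ref{thm:cont}, $g_h\in\cE^*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abr} \textsc{R. Abraham}, \emph{Bumpy metrics}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 1--3.

\bibitem{Ale} \textsc{G. Alessandrini}, \emph{Singular solutions of elliptic equations and the determination of conductivity by boundary measurements}, J. Differential Equations \textbf{84} (1990), 252--272.

\bibitem{AH} \textsc{Z. An, L.-H. Huang}, \emph{Local structure theory of Einstein manifolds with boundary}, arXiv:2405.17577.

\bibitem{And} \textsc{M. T. Anderson}, \emph{On boundary value problems for Einstein metrics}, Geom. Topol. \textbf{12} (2008), 2009--2045.

\bibitem{Ano} \textsc{D. V. Anosov}, \emph{Generic properties of closed geodesics}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 675--709.

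\bibitem{BCS} \textsc{R. Beig, P. T. Chru\'sciel, R. Schoen}, \emph{KIDs are non-generic}, Ann. Henri Poincar\'e \textbf{6} (2005), 155--194.

\bibitem{Bes} \textsc{A. L. Besse}, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Biq} \textsc{O. Biquard}, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. \textbf{15} (2008), 1091--1099.

\bibitem{BT} \textsc{H. W. Broer, F. M. Tangerman}, \emph{From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 345--362.

\bibitem{CDLS} \textsc{P. T. Chru\'sciel, E. Delay, J. M. Lee, D. N. Skinner}, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. \textbf{69} (2005), 111--136.

\bibitem{Cla} \textsc{A. Clarke}, \emph{Generic properties of geodesic flows on analytic hypersurfaces of Euclidean space}, Discrete Contin. Dyn. Syst. \textbf{42} (2022).

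\bibitem{DK} \textsc{D. DeTurck, J. Kazdan}, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.

\bibitem{Hen} \textsc{D. Henry}, \emph{Perturbation of the boundary in boundary-value problems of partial differential equations}, Cambridge University Press, 2005.

\bibitem{Hin} \textsc{P. Hintz}, \emph{The linearized Einstein equations with sources}, arXiv:2306.07715.

\bibitem{Hor} \textsc{L. H\"ormander}, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Isa} \textsc{R. A. Isaacson}, \emph{Gravitational radiation in the limit of high frequency II}, Phys. Rev. \textbf{166} (1968), 1272--1280.

\bibitem{KT} \textsc{W. Klingenberg, F. Takens}, \emph{Generic properties of geodesic flows}, Math. Ann. \textbf{197} (1972), 323--334.

\bibitem{Lee} \textsc{J. M. Lee}, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no.~864.

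\bibitem{Mal} \textsc{B. Malgrange}, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.

\bibitem{Maz} \textsc{R. Mazzeo}, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations \textbf{16} (1991), 1615--1664.

\bibitem{MP} \textsc{R. Mazzeo, F. Pacard}, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. \textbf{204} (2006), 379--412.

\bibitem{Nom} \textsc{K. Nomizu}, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem{Sta} \textsc{B. Staffa}, \emph{Bumpy metrics theorem for geodesic nets}, arXiv:2107.12446.

\bibitem{Whi1} \textsc{B. White}, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991), 161--200.

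\bibitem{Whi2} \textsc{B. White}, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. \textbf{139} (2017), 1149--1155.

\bibitem{Whi3} \textsc{B. White}, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.

\end{thebibliography}
\end{document}
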